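\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\br}{\mathbf r}
\newcommand{\ba}{\mathbf a}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}

\title{Mass gap and correlation length of planar random forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The arboreal gas is the measure on spanning forests in which each edge has weight $\beta>0$. Bauerschmidt, Crawford, Helmuth and Swan showed that its connection probabilities on $\Z^2$ decay at least polynomially, and conjectured exponential decay with a correlation length exponentially large in $\beta$. We prove this conjecture and identify the constant: the infinite-volume limit exists for every $\beta$, its correlation length $\xi(\beta)$ is finite, and $\log\xi(\beta)\sim 2\pi\beta/3$ as $\beta\to\infty$. This is the value predicted by asymptotic freedom. Exponential decay comes from an elementary comparison between splitting and merging trees. The constant comes from a derivation of the one-loop renormalisation group flow, based on a Ward identity for the associated hyperbolic sigma model.
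\end{abstract}

\maketitle

\section{The arboreal gas in two dimensions}

\subsection{Definition and main results}

Give the edges of $\Z^2$ weights $\beta_e\ge0$, of which finitely many are non-zero. The \emph{arboreal gas} is the probability measure
\[
\P[F]=\frac1Z\prod_{e\in F}\beta_e
\]
on acyclic sets of edges $F$. Weight $\beta$ on a finite subgraph $\Lambda$ and weight $0$ elsewhere gives the usual measure $\P_{\Lambda,\beta}$. We write $T_x$ for the vertex set of the tree containing $x$, and $x\lr y$ if $y\in T_x$. Distances in $\Z^2$ are measured in the supremum norm. The ball and sphere of radius $r$ about $x$ are $\Lambda_r(x)$ and $\partial\Lambda_r(x)$, and $\Lambda_r=\Lambda_r(0)$.

Conditioning on the state of some edges is the limit in which their weights tend to $0$ or $\infty$. Hence a bound that places no restriction on the weights outside a box also holds conditionally on the forest outside that box. In particular it holds for free and for wired boundary conditions. We use this throughout.

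\begin{theorem}\label{thm:gap}
There is an absolute constant $C$ such that, for every $\beta>0$, there is $L\le e^{C(1+\beta)}$ for which
\begin{equation}\label{eq:gap}
\P[0\lr\partial\Lambda_r]\le Ce^{-r/L}
\end{equation}
whenever $\beta_e\le\beta$ on $\Lambda_r$. For weights equal to $\beta$ on $\Lambda_r$, one can take $L=e^{(2\pi/3+o(1))\beta}$ as $\beta\to\infty$.
\end{theorem}

In particular $\P_{\Lambda,\beta}[0\lr x]\le Ce^{-|x|/L}$ for all $\beta$ and all finite $\Lambda\subset\Z^2$. The next theorem shows that the constant $2\pi/3$ is optimal.

\begin{theorem}\label{thm:xi}
Let $\beta>0$. Any sequence of arboreal gases whose weights equal $\beta$ on $\Lambda_n$, $n\to\infty$, converges weakly to a measure $\P_\beta$ that depends only on $\beta$. The limit
\[
\frac1{\xi(\beta)}=-\lim_{n\to\infty}\frac1n\log\P_\beta[0\lr(n,0)]
\]
exists and belongs to $(0,\infty)$. For $\eps>0$, $\beta\ge\beta_0(\eps)$ and all $x\in\Z^2$,
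\begin{equation}\label{eq:twosided}
c_\eps\exp\big(-|x|e^{-(2\pi/3-\eps)\beta}\big)\le\P_\beta[0\lr x]\le C\exp\big(-|x|e^{-(2\pi/3+\eps)\beta}\big),
\end{equation}
where $c_\eps>0$. Consequently, as $\beta\to\infty$,
\[
\log\xi(\beta)\sim\frac{2\pi}3\beta,\qquad \log\E_\beta|T_0|\sim\frac{4\pi}3\beta .
\]
\end{theorem}

The constant is found by computing the two-point function below the correlation length.

\begin{theorem}\label{thm:profile}
Let $\beta\to\infty$, and let $B$ be a square of side $\ell\in2^{\mathbb N}$ with $\log\ell/(2\pi\beta)\to s\in[0,\infty)$. Then
\[
\frac1{|B|^2}\sum_{x,y\in B}\P_\beta[x\lr y]\longrightarrow(1-3s)_+^{2/3}.
\]
\end{theorem}

\subsection{Context and conjectured behaviour}

Bauerschmidt, Crawford, Helmuth and Swan proved that $\P_{\Lambda,\beta}[0\lr x]\le|x|^{-c_\beta}$ \cite[Theorem~1.3]{BCHS}. To our knowledge this has remained the best bound for large $\beta$, and even $\E_\beta|T_0|<\infty$ was open. Theorems~\ref{thm:gap} and~\ref{thm:xi} prove their mass gap conjecture \cite[Conjecture~1.7]{BCHS}.

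The conjecture originates with Caracciolo, Jacobsen, Saleur, Sokal and Sportiello \cite{CJSSS}. They identified the model perturbatively with the $O(N)$ model at $N=-1$ and predicted $\xi(\beta)\sim C_\xi\beta^{1/3}e^{2\pi\beta/3}$. We establish the exponential factor. The two-loop factor $\beta^{1/3}$ is not proved here.

\subsection{Related literature}

Exponential decay for small $\beta$ follows by comparison with percolation \cite{BCHS}; see also \cite{BFO,DDF}. For $d\ge3$ there is a percolation transition \cite{BCH}. Independence of the boundary condition for all $\beta$ is asked about in \cite[Question~6.4]{BFO}, and on $\Z^2$ it is derived from a conjectural correlation inequality in \cite{CR}. We need no such inequality. Our boundary conditions are those that can be realised in the plane.

For the $O(N)$ models with $N\ge3$, exponential decay at all temperatures was recently proved by OpenAI \cite{OA1} and by Ding, Huang and Yang \cite{DHY}, and sharp mass bounds for $N=4$ appear in \cite{OA2}. The arboreal gas is not among these models, and we do not use these results. The picture of defects on all scales thinning out the medium is common to \cite{DHY} and our Section~\ref{sec:gap}.

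Section~\ref{sec:flow} starts from the integral formula of \cite{BCHS}. Controlling such fields by Ward identities and effective resistances goes back to Disertori, Spencer and Zirnbauer \cite{DSZ}. We also use the subadditive energies of stochastic homogenisation \cite{AKM}, and the circuit argument familiar from two-dimensional degenerate elliptic equations \cite{BS}. The second-order computation in Proposition~\ref{prop:step} is an infinitesimal form of Dykhne's geometric mean formula \cite{Dy}. Facts about electrical networks can be found in \cite{LP}.

\subsection{Outline}

Section~\ref{sec:gap} proves \eqref{eq:gap} with $L\le e^{C(1+\beta)}$. Section~\ref{sec:flow}, which is independent of it, shows that the effective value of $\beta$ at distance $e^{2\pi\beta s}$ is $(1-3s)\beta$. Section~\ref{sec:sharp} combines the two. Appendix~\ref{app} constructs $\P_\beta$ and $\xi(\beta)$.

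\section{Exponential decay}\label{sec:gap}

In this section $C$ denotes absolute constants. We may assume $\beta\ge1$.

\subsection{Splitting and merging trees}

We identify trees with their vertex sets. Let $\tau(A)$ be the total weight of the spanning trees of the subgraph induced by $A$. The partition of $\Z^2$ into trees has probability proportional to $\prod_T\tau(T)$. A \emph{splitting} of $T$ is an unordered partition $\{S,S'\}$ of $T$ into two non-empty sets, and we give it mass
\[
\nu_T(S,S')=\tau(S)\tau(S')/\tau(T).
\]
Let $R_T$ be the effective resistance in the network induced by $T$, with conductances $\beta_e$. By Kirchhoff's formula, the splittings that separate $x$ from $y$ have total mass $R_T(x,y)$.

\begin{lemma}\label{lem:merge}
For any function $m\ge0$ of finite vertex sets,
\[
\E\sum_T\sum_{\{S,S'\}}\nu_T(S,S')\min\{m(S),m(S')\}\le3\,\E\sum_Tm(T).
\]
\end{lemma}

\begin{proof}
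Splitting $T$ multiplies the weight of the partition by $\nu_T(S,S')$. So the left-hand side equals $\E\sum\min\{m(S),m(S')\}$, summed over pairs of distinct trees joined by an edge of positive weight. These pairs are the edges of a simple planar graph. For every $a>0$, the number of pairs with both $m(S),m(S')>a$ is therefore at most three times the number of trees with $m(T)>a$. Integrate over $a$.
\end{proof}

Call a set \emph{$\ell$-long} if its diameter is at least $\ell$.

\begin{lemma}\label{lem:split}
Let $\ell_j=2^j\ell$ and $J\ge1$. Suppose $x,y\in T$, $|x-y|\ge2\ell_J$, and $\beta_e\le\beta$ on $\Lambda_{\ell_J}(x)$. The splittings of $T$ into two $\ell$-long sets separating $x$ from $y$ have mass at least
\[
\frac1{4\beta}\sum_{j=1}^J\frac1{d_j(x)},\qquad\text{where } d_j(x)=\ell_j^{-2}|T\cap\Lambda_{\ell_j}(x)|.
\]
\end{lemma}

\begin{proof}
Let $A_x=T\cap\Lambda_{\ell-1}(x)$ and $x\in S\subset A_x$. If $\tau(T\setminus S)>0$, the logarithmic derivative of $\tau(T\setminus S)/\tau(T)$ in the weight of a (possibly new) edge $uv$ outside $A_x$ is $R_{T\setminus S}(u,v)-R_T(u,v)\ge0$. Thus wiring $T\setminus A_x$ can only increase $\nu_T(S,T\setminus S)$. By Kirchhoff's formula in the wired network, the splittings with $x\in S\subset A_x$ have mass at most $R_T(x,T\setminus A_x)$. The same holds at $y$, so the required mass is at least
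\[
R_T(x,y)-R_T(x,T\setminus A_x)-R_T(y,T\setminus A_y).
\]
Consider the unit current from $x$ to $y$. Its energy on the edges meeting $A_x$ is at least $R_T(x,T\setminus A_x)$, and similarly at $y$. For $\ell<k\le\ell_J$, its energy on the edges from $\Lambda_{k-1}(x)$ to $\partial\Lambda_k(x)$ is at least $1/(\beta|T\cap\partial\Lambda_k(x)|)$. These sets of edges are disjoint. Sum over $\ell_{j-1}<k\le\ell_j$ using Cauchy--Schwarz.
\end{proof}

\subsection{Thinning of large trees}

Weights are \emph{regular} on a set if they are at most $\beta$ there. Everything below remains valid if regular is instead taken to mean equal to $\beta$. The scales $\ell$ and $L$ are powers of $2$.

Let $M_\ell(r)$ be the number of vertices of $\Lambda_r$ in $\ell$-long trees, and $N_\ell(r)$ the number of $\ell$-long trees meeting $\Lambda_r$. Whether $T_x$ is $\ell$-long depends only on the edges in $\Lambda_\ell(x)$. Consider the following properties, each required for all weights regular on $\Lambda_{10\ell}$:
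\[
\mathsf P_1(\ell,\theta):\ \E M_\ell(\ell)\le\theta\ell^2,\qquad\qquad
\mathsf P_2(\ell,\sigma):\ \E\sum_T|T\cap\Lambda_\ell|^2\le\sigma^2\ell^4 .
\]
Note that $\mathsf P_1(\ell,9)$ always holds. Let $r\ge\ell$, and let the weights be regular on $\Lambda_{r+10\ell}$. Covering $\Lambda_r$ by translates of $\Lambda_\ell$, and using Minkowski's inequality for $\mathsf P_2$, the two properties respectively give
\begin{equation}\label{eq:cover}
\E M_\ell(r)\le C\theta r^2,\qquad \E\sum_T|T\cap\Lambda_r|^2\le C\sigma^2r^4 .
\end{equation}

\begin{lemma}\label{lem:count}
Assume $\mathsf P_1(\ell,\theta)$ with $\theta\le9$.
\begin{enumerate}
\item[(a)] If $L\ge20\ell/\theta$, then $\mathsf P_1(L,C\theta)$ and $\mathsf P_2(L,C\theta)$ hold.
\item[(b)] If $L\ge8\ell(\log_22\ell)^3$ and the weights are regular on $\Lambda_{10L}$, then $\E N_L(L)\le C\beta\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
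(a) The first claim is \eqref{eq:cover}. For the second, trees that are not $\ell$-long contribute at most $C\ell^2L^2$, and the others at most $M_\ell(L)^2$. Take two covering boxes whose centres are more than $12\ell$ apart. By conditioning, the product of their contributions to $M_\ell(L)$ has mean at most $\theta^2\ell^4$. Hence $\E M_\ell(L)^2\le C\theta^2L^4+C\ell^2L^2$.

(b) Put $r_j=8^{j-k}L$ and $b_j=2L-r_j$ for $0\le j\le k$, where $k$ is such that $\ell\le r_0<8\ell$. An $r_{j+1}$-long tree $T$ meeting $\Lambda_{b_{j+1}}$ at $x$ contains a point $y$ with $|x-y|=4r_j$. By Lemma~\ref{lem:split} with $J=1$, its splittings into two $r_j$-long sets that both meet $\Lambda_{b_j}$ have mass at least $r_j^2/(\beta|T\cap\Lambda_{2L}|)$. Apply Lemma~\ref{lem:merge} with $m$ the indicator of such sets. By Cauchy--Schwarz,
\[
\big(\E N_{r_{j+1}}(b_{j+1})\big)^2\le3\beta r_j^{-2}\,\E M_\ell(2L)\,\E N_{r_j}(b_j).
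\]
So $n_j=(r_j/L)^2\E N_{r_j}(b_j)$ satisfies $n_{j+1}^2\le C\beta\theta n_j$ and $n_0\le C\theta\ell^2$. Thus $n_k\le C\beta\theta(\ell^2)^{2^{-k}}$, and $2^k\ge\log_22\ell$.
\end{proof}

The next lemma is the main step. Thin trees have high resistance, so they split easily, which makes large trees thinner still.

\begin{lemma}\label{lem:thin}
Assume $\mathsf P_1(\ell,\theta)$ and $\mathsf P_2(\ell,\sigma)$. Let $J\ge1$, and let $A\ge8$ be a power of $2$. Then $\mathsf P_1(2^JA\ell,\theta')$ holds with
\[
\theta'=C\sigma\sqrt{\beta\theta/J}+C\beta A^{-2}.
\]
\end{lemma}

\begin{proof}
Let $r=2^J\ell$ and $L=Ar$. Set $m(S)=|S\cap\Lambda_L|$ if $S$ is $\ell$-long, and $m(S)=0$ otherwise. Call $T$ \emph{heavy} if $|T\cap\Lambda_L|\ge2|\Lambda_{2r}|$, and let $\mathcal H$ be the set of vertices of $\Lambda_L$ in heavy trees. Lemma~\ref{lem:count}(b), applied to $\mathsf P_1(1,9)$, gives $\E N_L(L)\le C\beta$. Hence
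\[
\E M_L(L)\le\E|\mathcal H|+C\beta r^2 .
\]

If $S$ and $S'$ are both $\ell$-long, then $\min\{m(S),m(S')\}\ge m(S)m(S')/m(T)$. The numerator counts the pairs in $T\cap\Lambda_L$ separated by the splitting. If $T$ is heavy, then for each $x$ at least half of the points $y\in T\cap\Lambda_L$ have $|x-y|\ge2r$. Let $\bar d(x)=J^{-1}\sum_{j=1}^Jd_j(x)$, computed in $T_x$. Lemmas~\ref{lem:split} and~\ref{lem:merge} give
\[
\frac J{16\beta}\,\E\sum_{x\in\mathcal H}\frac1{\bar d(x)}\le3\,\E M_\ell(L)\le C\theta L^2 .
\]
On the other hand, cover $\Lambda_L$ by balls of radius $\ell_j$ and apply the second bound of \eqref{eq:cover} to their doubles. This gives $\E\sum_{x\in\Lambda_L}d_j(x)\le C\sigma^2L^2$ for each $j$. By Cauchy--Schwarz, $(\E|\mathcal H|)^2\le C\beta\theta\sigma^2L^4/J$.
\end{proof}

\begin{proposition}\label{prop:gap}
Assume $\mathsf P_1(\ell_0,\theta_0)$ with $\theta_0\le9$. Then \eqref{eq:gap} holds for all weights regular on $\Lambda_r$, with
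\[
\log L\le\log\ell_0+C\beta\theta_0+C\log^2(2\beta)+C\log\log(4\ell_0).
\]
\end{proposition}

\begin{proof}
Let $\eta>0$ be a small absolute constant. Suppose $\mathsf P_1(\ell,\theta)$ holds with $\eta/\beta\le\theta\le9$. Apply Lemma~\ref{lem:count}(a), and then Lemma~\ref{lem:thin} with $J=\lceil C\beta\theta\rceil$ and $A$ of order $\sqrt{\beta/\theta}$. We obtain $\mathsf P_1(\ell',\theta/2)$ with $\log(\ell'/\ell)\le C\beta\theta+C\log(2\beta)$. After at most $C\log(2\beta)$ such steps, $\theta\le\eta/\beta$. Lemma~\ref{lem:count}(b) now gives an $L$ of the stated size with $\E N_L(L)\le C\eta$ for all weights regular on $\Lambda_{10L}$.

Call $z\in L\Z^2$ \emph{bad} if an $L$-long tree meets $\Lambda_L(z)$. This event depends only on the edges in $\Lambda_{2L}(z)$. If $\Lambda_{10L}(z)\subset\Lambda_r$, its conditional probability given the edges outside $\Lambda_{10L}(z)$ is at most $C\eta$. On the event $0\lr\partial\Lambda_r$, there is a self-avoiding path in $L\Z^2$ from $0$ consisting of $n=\lfloor r/L\rfloor-10$ bad sites. At least $n/C$ of these are pairwise more than $12L$ apart. The probability is thus at most $4^n(C\eta)^{n/C}\le e^{-n}$.
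\end{proof}

Taking $\ell_0=1$ and $\theta_0=9$ proves the first assertion of Theorem~\ref{thm:gap}.

\section{Renormalisation of the hyperbolic sigma model}\label{sec:flow}

\subsection{Horospherical coordinates and a Ward identity}

Restrict to a connected component $V$ of the edges of positive weight. For $t\in\R^V$ set
\[
c_{xy}=\beta_{xy}e^{t_x+t_y},\qquad\phi_x=e^{-2t_x},\qquad D(t)=\prod_x\phi_x\sum_{\mathcal T}\prod_{e\in\mathcal T}c_e,
\]
where $\mathcal T$ runs over spanning trees. A function has \emph{degree} $d$ if $F(t+a)=e^{da}F(t)$ for all constants $a$. For $F$ of degree $3$, let
\[
[F]=\frac1Z\int F(t)\,e^{-\sum_{xy}\beta_{xy}(\cosh(t_x-t_y)-1)}D(t)^{3/2}\,\delta_0(dt_o)\prod_{x\ne o}\frac{dt_x}{\sqrt{2\pi}} .
\]
As $D$ has degree $-2$, the integrand is invariant under shifts, so $[F]$ does not depend on the vertex $o$. In this notation the representation of \cite[Section~2.6]{BCHS} reads
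\begin{equation}\label{eq:magic}
[e^{3t_x}]=1,\qquad[e^{2t_x+t_y}]=\P[x\lr y].
\end{equation}

Let $\Delta f(x)=\sum_yc_{xy}(f_y-f_x)$, and let $\cE$ be its Dirichlet energy. For $f$ with zero sum, $Gf$ denotes a solution of $-\Delta v=f$. We write $\cR(f,f')=\langle f,Gf'\rangle$ and $\cR(f)=\cR(f,f)$; quadratic forms are extended to complex arguments as Hermitian forms. Gradients $\nabla F$ of functions of $t$ are taken in $t$. For a square $B$ with uniform probability measure $\rho_B$, define
\[
\Phi^{(p)}_B=\avg_{x\in B}\phi_x^p,\qquad\Phi_B=\Phi_B^{(1)},\qquad
\chi_B=\Phi_B-5\avg_{x\in B}\cR(\delta_x-\rho_B).
\]
The variable $\chi_B$ will be our block spin.

\begin{lemma}\label{lem:ward}
Let $u=\rho_{B'}-\rho_B$, and let $v=Gu$ with $\langle\rho_B,v\rangle=0$. Let $F$ be locally Lipschitz of degree $5$, with $F$ and $\nabla F$ of at most exponential growth. Then
\begin{equation}\label{eq:ward}
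[(\chi_{B'}-\chi_B)F]=[\,5\cR(u)F-2\langle v,\nabla F\rangle\,].
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be the Green function of $-\Delta$ vanishing at $o$, and $\hat g(z)=g_{zz}$. For $z\ne o$, direct differentiation and Kirchhoff's formula give
\[
\partial_z\sum_{xy}\beta_{xy}\cosh(t_x-t_y)=\tfrac12\Delta\phi(z),\qquad
\partial_z\log D=\sum_wc_{zw}(g_{zz}+g_{ww}-2g_{zw})-2=\Delta\hat g(z).
\]
Since $\sum_zg_{xz}\Delta f(z)=f_o-f_x$, we also have
\[
\sum_z\partial_zg_{xz}=-\sum_{\{z,w\}}c_{zw}(g_{xz}-g_{xw})(g_{zz}-g_{ww})=-g_{xx}.
\]
Integration by parts along the vector field $(g_{xz})_z$ therefore yields
\[
[(\phi_x-\phi_o-5g_{xx})F]=-2\Big[\sum_zg_{xz}\partial_zF\Big].
\]
Average over $x\in B'$ and over $x\in B$, and subtract. As $\avg_{x\in B}g_{xx}=\langle\rho_B,g\rho_B\rangle+\avg_{x\in B}\cR(\delta_x-\rho_B)$, the left-hand side of \eqref{eq:ward} equals $[5\langle\rho_{B'}+\rho_B,gu\rangle F-2\langle gu,\nabla F\rangle]$. Because $\sum_z\partial_zF=5F$, this is unchanged when a constant is added to $gu$.
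\end{proof}

\subsection{Deterministic estimates}

In this subsection the weights equal $\beta\geq 1$ on all squares that occur. The square concentric with $A$ and $\lambda$ times as wide is denoted $\lambda A$. We use that $1/c_{xy}\le(\phi_x+\phi_y)/2\beta$.

\begin{lemma}\label{lem:osc}
Let $A$ be a square.
\begin{enumerate}
\item[(a)] If $f$ is supported in $A$, has zero sum, and $|f|\le1/|A|$, then $\osc Gf\le C\Phi_A/\beta$.
\item[(b)] If $|\Delta v|\le1/|A|$ on $3A$, then $\osc_Av\le C\Phi_{5A}/\beta+C(\cE(v)\Phi_{5A}/\beta)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the maximum principle, $v=Gf$ attains its extremes in $A$. A level $a$ between them divides $A$ into $\{v>a\}$ and $\{v\le a\}$. Let $m$ be the size of the smaller part, and $\Pi_a$ the set of edges of $A$ joining the parts. By isoperimetry, $m\le C|\Pi_a|^2$. The total current leaving $\{v>a\}$ is at most $m/|A|$. By Cauchy--Schwarz,
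\[
m\le C\frac m{|A|}\sum_{xy\in\Pi_a}\frac1{c_{xy}|v_x-v_y|}.
\]
Cancel $m$ and integrate over $a$ to obtain $|A|\osc v\le C\sum_{e\subset A}1/c_e$.

(b) The set $3A\setminus A$ consists of $|A|^{1/2}$ disjoint square circuits. By Cauchy--Schwarz, for any $v$ one of them, $\Gamma$, satisfies
\begin{equation}\label{eq:circuit}
\osc_\Gamma v\le|A|^{-1/2}\sum_{xy\subset3A}|v_x-v_y|\le C(\cE(v)\Phi_{3A}/\beta)^{1/2}.
\end{equation}
Extend $-\Delta v|_{3A}$ to a function $f$ on $5A$ with zero sum and $|f|\le C/|A|$. Apply (a) to $f$, and the maximum principle inside $\Gamma$ to $v-Gf$.
\end{proof}

A \emph{box} is a square whose side is a power of $2$; single vertices are boxes. Any two boxes $B'\subset B$ are joined by a chain $B'=A_0\subset\dots\subset A_n=B$ in which the side doubles at each step. For $u$ and $v$ as in Lemma~\ref{lem:ward}, part (a) gives
\begin{equation}\label{eq:chain}
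\max\{\cR(u),\sup|v|\}\le\osc v\le\frac C\beta\sum_{l=1}^n\Phi_{A_l}.
\end{equation}
Suppose $B$ is partitioned into $N^2$ equal boxes $B_i$, and put $u_i=\rho_{B_i}-\rho_B$. Decomposing the variance for the quadratic form $\cR$, and using \eqref{eq:chain} with dyadic chains, we get
\begin{equation}\label{eq:drift}
\avg_i\chi_{B_i}-\chi_B=5\avg_i\cR(u_i)\le C\frac{\log N}\beta\Phi_B .
\end{equation}
By Rayleigh monotonicity, $\|\nabla\cR(f)\|_1\le2\cR(f)$. Taking the $B_i$ to be single vertices, we conclude that
\begin{equation}\label{eq:chibd}
|\chi_B|+\|\nabla\chi_B\|_1\le C\Phi_B\qquad\text{if }|B|\le e^{5\beta}.
\end{equation}

Let $\chi_B^{\rm loc}$ be defined like $\chi_B$, but in the network restricted to $3B$. It depends only on $t|_{3B}$, and it also satisfies \eqref{eq:chibd}.

\begin{lemma}\label{lem:loc}
If $|B|\le e^{5\beta}$, then $|\chi_B-\chi_B^{\rm loc}|\le C\beta^{-1/2}\Phi_{3B}$.
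\end{lemma}

\begin{proof}
For $x,y\in B$, let $R\le R'$ be their resistances in the full and the restricted network. Let $w$ be the potential of the unit current in the latter. By \eqref{eq:circuit}, on some circuit $\Gamma$ it takes values in an interval $[a,a+\eta]$ with $\eta\le C(R'\Phi_{3B}/\beta)^{1/2}$. Define $\tilde w=(w-a-\eta)_+-(a-w)_+$ inside $\Gamma$, and $\tilde w=0$ elsewhere. Then
\[
R\ge2(\tilde w_x-\tilde w_y)-\cE(\tilde w)\ge R'-2\eta .
\]
Average over $x,y$, using $\avg_{x,y}R=2\avg_x\cR(\delta_x-\rho_B)$ and $\avg_{x,y}R'\le C\Phi_B$.
\end{proof}

\subsection{Tilted measures and the flow}

From now on $\beta\to\infty$ along a sequence, and all objects, including the weights, may depend on $\beta$. A box $B$ of side $\ell$ has \emph{scale} $s$ if $\log\ell/(2\pi\beta)\to s$ and the weights equal $\beta$ on $\lambda B$ for some $\lambda\to\infty$. Our assertions concern all such sequences. By choosing worst cases and passing to subsequences, they are therefore uniform over families of boxes and of weights.

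Call a function $W>0$ \emph{tame} if it has a fixed degree and $\|\nabla W\|_1\le QW$ for a constant $Q$ independent of $\beta$. Products and powers of tame functions are tame. Sums and maxima of tame functions of the same degree are tame with the same $Q$. A tame $W$ of degree $3$ defines a probability measure $P_W$, with expectation $E_WY=[WY]/[W]$ on functions of degree $0$.

For tame $X,Y$ of degree $d$, write $X\preceq Y$ if $\limsup\,[WX]/[WY]\le1$ for all tame $W$ of degree $3-d$. Write $X\approx Y$ if also $Y\preceq X$. These relations can be multiplied, and averaged over families. Moreover,
\begin{equation}\label{eq:order}
X\preceq Y\iff(X/Y-1)_+\to0\text{ in probability under every }P_W,
\end{equation}
and the convergence then holds in every $L^p(P_W)$. Indeed, iterating $X\preceq Y$ gives $\limsup E_W(X/Y)^n\le1$ for all $n$. The converse follows by using the measure $P_{WX}$.

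Put $K(s)=1-3s$. Fix $s_*<1/3$, and set
\[
\gamma=\tfrac12K(s_*)^{5/3},\qquad X_B=\max\{\chi_B,\gamma\Phi_B\}.
\]
By \eqref{eq:chibd}, $X_B$ is tame, and $\gamma\Phi_B\le X_B\le\Phi_B$. The goal of this section is the following result.

\begin{proposition}\label{prop:flow}
Let $B$ have scale $s\le s_*$, and let $p\in\R$. Then
\begin{equation}\label{eq:flow}
\Phi_B^{(p)}\approx K(s)^{-p(2p+3)/3}X_B^p .
\end{equation}
Moreover, for every tame $W$ of degree $3$, $E_W(\phi_y/\phi_x)$ is bounded uniformly in $x,y\in B$.
\end{proposition}

We argue by induction on the scale, using the hypothesis
\[
\mathsf H(s_1):\quad P_W[\chi_B<\gamma\Phi_B]\to0\ \text{ for all tame $W$ of degree $3$ and all boxes of scale at most $s_1$.}
\]
Until the end of the section we assume $\mathsf H(s_1)$ for some $s_1\le s_*$, and all scales are at most $s_1$. Constants $C$ and $O(\cdot)$ may depend on $s_*$ and $p$. \emph{They depend on the constant $Q$ of $W$ only where this is indicated.} The limit $\beta\to\infty$ is always taken first.

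\begin{lemma}\label{lem:apriori}
Let $B'\subset B$ have scales $s'\le s$.
\begin{enumerate}
\item[(a)] If $p$ is even and $s-s'\le\delta\le\delta_0(p,Q)$, then $X_{B'}/X_B-1$ and $X_B/X_{B'}-1$ have norm at most $C_Q\sqrt\delta+o(1)$ in $L^p(P_W)$. In particular, $X_{B'}\approx X_B$ if $s=s'$.
\item[(b)] For any $s'$ and $s$, all positive and negative moments of $X_{B'}/X_B$ under $P_W$ are bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a chain $(A_j)$ as in \eqref{eq:chain}; its length is at most $C\beta\delta$. Fix $k$, and put $y_j=X_{A_j}/X_{A_k}$ and $\mu=\max_jE_W(y_j-1)^p<\infty$. Apply \eqref{eq:ward} to the nested pair $A_j,A_k$ with $F=W(y_j-1)^{p-1}/X_{A_k}$, and divide by $[W]$.

Up to sign, the left-hand side is $E_W(y_j-1)^p+o(1)(1+\mu)$. Here we replaced $\chi$ by $X$, using \eqref{eq:chibd} and $\mathsf H(s_1)$ for the tame function $W(1+y_j)^p$. By \eqref{eq:chain} and H\"older's inequality, the right-hand side is bounded by
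\[
C_Q\delta\max_lE_W\big[y_l\big(|y_j-1|^{p-1}+y_j|y_j-1|^{p-2}\big)\big]\le C_Q\delta(\mu^{1-2/p}+\mu).
\]
For small $\delta$ this gives $\mu\le C_Q\delta^{p/2}+o(1)$. Take $k$ to be either end of the chain.

(b) Insert boundedly many boxes between $B'$ and $B$, with consecutive scales differing by a small $\delta$. Then $E_W(X_{B'}/X_B)^p$ is a product of terms $E_{W'}(X_{A'}/X_A)^p$, where $A'\subset A$ are consecutive and $W'=W(X_A/X_B)^p$. These $W'$ share a constant $Q'$ that does not depend on $\delta$, so (a) bounds each term.
\end{proof}

Since $X_{\{x\}}=\phi_x$, the lemma shows that $\phi_x\approx\phi_y$ for neighbours $x,y$. It also shows that $\Phi^{(p)}_{\lambda B}/X_B^p$ has bounded moments for fixed $\lambda$ and $p$.

\subsection{Covariances}\label{sec:cov}

Let $B$ have side $L$ and scale $s'+\delta$, with $\delta>0$. Partition it into boxes $B_i$ of scale $s'$, indexed by $i\in\{0,\dots,N-1\}^2$, so that $\log N/(2\pi\beta)\to\delta$. Abbreviate $X=X_B$, $X_i=X_{B_i}$, and so on. Put
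\[
z_i=i/N,\qquad h_i=X_i/X-1,\qquad v_i=Gu_i\ \text{ with }\langle\rho_B,v_i\rangle=0 .
\]
Fix $W$, and let $\|\cdot\|_p$ be the norm under the product of $P_W$ and the uniform measure on $i$. A quantity is \emph{negligible} if it tends to $0$ in all these norms. By $\mathsf H(s_1)$ and Lemmas~\ref{lem:loc} and~\ref{lem:apriori}, the quantities $(\chi_B-X)/X$, $(\chi_i-X_i)/X$ and $(\chi_i^{\rm loc}-X_i)/X$ are negligible. We take $\delta$ small depending on $Q$ and $p$. Lemma~\ref{lem:apriori} and \eqref{eq:chain} then give
\begin{equation}\label{eq:small}
\|h\|_8\le C_Q\sqrt\delta,\qquad\|X^{-1}\osc v_i\|_4\le C\delta .
\end{equation}

For frequencies $k\in\Z^2\cap(-N/2,N/2]^2$, let $|k|$ be the Euclidean norm, and set
\[
f_k(z)=e^{-2\pi\mathrm ik\cdot z},\qquad\hat u_k=\avg_if_k(z_i)u_i,\qquad\sigma_k=E_W[\cR(\hat u_k)/X].
\]
By Parseval's identity and \eqref{eq:drift}, $\sum_k\sigma_k=E_W\avg_i\cR(u_i)/X\le C\delta$.

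\begin{lemma}\label{lem:cov}
Let $M$ be a Fourier multiplier on $(\Z/N\Z)^2$ with real even symbol $m$, where $|m|\le1$ and $m(0)=0$. Let $p=\pm1$. Let $Y_i$ be locally Lipschitz functions of $t|_{3B_i}$ of degree $-2p$, with $|Y_i|+\|\nabla Y_i\|_1\le C\Phi^{(p)}_{3B_i}$. Put $y_i=Y_i/X^p$. Then, for any constant $\alpha$,
\[
E_W\avg_iy_i(Mh)_i=4p\alpha\sum_km(k)\sigma_k+O(\delta\|y-\alpha\|_4)+o(1).
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:ward} to $B_j\subset B$ with $F=\tilde W(MY)_j$, where $\tilde W=WX^{-p-1}$, and average over $j$. The operator $M$ is symmetric, contracts $\ell^2$, and annihilates constants. With $\zeta=My$ and $w=Mv$, the left-hand side of the lemma therefore equals, up to $o(1)$,
\[
5E_W\avg_j\zeta_j\frac{\cR(u_j)}X
-2E_W\Big\langle\frac{\avg_j\zeta_jv_j}X,\nabla\log\tilde W\Big\rangle
-2E_W\avg_i\frac{\langle w_i,\nabla Y_i\rangle}{X^{p+1}} .
\]
The first term is $O(\delta\|y-\alpha\|_2)$ by \eqref{eq:small}.

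The second term is $o(1)$, because $E_W[X^{-1}\sup|\avg_j\zeta_jv_j|]\to0$. To see this, split the average. The indices with $|\zeta_j|\le\sqrt\beta$ give the potential of a function bounded by $2\sqrt\beta/|B|$. By Lemma~\ref{lem:osc}(a) they contribute $O(\beta^{-1/2})$. The other indices contribute at most $\beta^{-1/4}\|\zeta\|_2^{3/2}\|X^{-1}\osc v_j\|_4$.

For the third term, note that $-\Delta w_i=\sum_jM_{ij}\rho_j$ is bounded by $1/|B_i|$, and that
\[
\avg_i\cE(w_i)=\avg_i\cR((Mu)_i)\le\avg_i\cR(u_i)\le CX .
\]
Lemma~\ref{lem:osc}(b), with $A=3B_i$, shows that $X^{-1}\osc_{3B_i}w_i$ is negligible in $L^{3/2}$. So we may replace $w_i$ by the constant $\langle\rho_i,w_i\rangle=\cR(u_i,(Mu)_i)$. Since $\sum_z\partial_zY_i=-2pY_i$, the third term is
\[
4pE_W\avg_iy_i\,\cR(u_i,(Mu)_i)/X+o(1).
\]
By Cauchy--Schwarz for $\cR$ and \eqref{eq:small}, replacing $y_i$ by $\alpha$ costs $O(\delta\|y-\alpha\|_4)$. Parseval's identity finishes the proof.
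\end{proof}

Taking $Y_i=\chi_i^{\rm loc}$ and $\alpha=p=1$ gives
\begin{equation}\label{eq:var}
E_W\avg_ih_i(Mh)_i=4\sum_km(k)\sigma_k+O_Q(\delta^{3/2})+o(1).
\end{equation}
By \eqref{eq:drift}, $E_W\avg h=5\sum_k\sigma_k+o(1)$ and $E_W(\avg h)^2=O(\delta^2)$. Use \eqref{eq:var} with $m=1_{k\ne0}$, and Taylor's formula with the remainder controlled by Lemma~\ref{lem:apriori}(a). For every real $p$ we obtain
\begin{equation}\label{eq:ito}
E_W\avg_i(X_i/X)^p=1+p(2p+3)\sum_k\sigma_k+O_Q(\delta^{3/2})+o(1).
\end{equation}

\emph{Iteration.} Estimates such as \eqref{eq:ito} are combined as follows. Subdivide a box $B$ of scale $s>0$ down to single vertices, in $n$ steps with $\delta=s/n$. Fix a tame $W'$ of degree $3+2p$. For each box $A$ in this hierarchy, apply the estimate with $W=W'X_A^p$. All these $W$ have the same constant $Q$. The estimate compares $[W'X_A^p]$ with the average of the same quantity over the children of $A$. Sum over the boxes of each level and multiply over the levels. Finally let $n\to\infty$, which removes the errors $O_Q(\delta^{3/2})$. For $p=-1$, where $p(2p+3)<0$, this already gives
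\begin{equation}\label{eq:minus}
\Phi_B^{(-1)}\preceq X_B^{-1}.
\end{equation}

\subsection{Homogenisation}

It remains to compute $\sigma_k$. A \emph{field} on a box $A$ is a function on the set $E(A)$ of edges going up or to the right from a vertex of $A$. We view it as a map $A\to\R^2$. Let $\cG_A$ be the space of lattice gradients of finitely supported functions, and $\cC_A$ the space of divergence-free flows, in both cases vanishing off $E(A)$. The two spaces are orthogonal to each other and to constant fields. For $\omega\in\R^2$ define quadratic forms
\[
r_A(\omega)=\min_{\theta\in\cC_A}\frac1{|A|}\sum_{xy\in E(A)}e^{-t_x-t_y}(\omega+\theta)_{xy}^2,\qquad
a_A(\omega)=\min_{\theta\in\cG_A}\frac1{|A|}\sum_{xy\in E(A)}e^{t_x+t_y}(\omega+\theta)_{xy}^2 .
\]
They are tame for $\omega\ne0$. By orthogonality and Cauchy--Schwarz, $(\omega\cdot\omega')^2\le r_A(\omega)a_A(\omega')$. That is, $r_A\ge a_A^{-1}$ as matrices.

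Let $\eps(s)$ be the least $\eps\ge0$ such that, for all boxes $A$ of scale $s$ and all unit vectors $\omega$,
\[
r_A(\omega)\preceq e^\eps X_A/K(s),\qquad a_A(\omega)\preceq e^\eps K(s)/X_A .
\]
Choosing $\theta=0$ gives $r_A(\omega)\preceq\Phi_A$ and $a_A(\omega)\preceq\Phi_A^{(-1)}$. So $\eps(s)\le C$ by \eqref{eq:minus}, and $\eps(0)=0$ by Lemma~\ref{lem:apriori}(a).

Return to the setting of Section~\ref{sec:cov}, with $K=K(s')$ and $\eps=\eps(s')$. Put $\br_A=Kr_A/X$ and $\ba_A=Xa_A/K$. Apply \eqref{eq:order} to finite nets of unit vectors, and use $r_A\ge a_A^{-1}$. Up to negligible errors we obtain the matrix inequalities
\begin{equation}\label{eq:sandwich}
e^{-\eps}\le(1+h_i)^{-1}\br_i\le e^\eps,\qquad e^{-\eps}\le(1+h_i)\ba_i\le e^\eps .
\end{equation}
Thus $\|\br-I\|_4+\|\ba-I\|_4\le C\eta+o(1)$, where $\eta=\eps+C_Q\sqrt\delta$.

A trigonometric polynomial on $\R^2/\Z^2$ is \emph{banded} if its frequencies satisfy $\beta\le|k|\le N/\beta$. The \emph{step field} of a vector function $j$ on $\R^2/\Z^2$ is the field equal to $j(z_i)$ on $B_i$.

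\begin{lemma}\label{lem:glue}
If $f$ is banded, the step field of $\nabla f$ lies within $C\beta^{-1/16}\|\nabla f\|_{L^8}$ of $\cG_B$ in the normalised $\ell^4(B)$ norm. The same holds for $\nabla^\perp f$ and $\cC_B$.
\end{lemma}

\begin{proof}
Bernstein's inequalities give $\beta\|f\|_{L^8}+\beta N^{-1}\|\nabla^2f\|_{L^8}\le C\|\nabla f\|_{L^8}$. Let $\psi$ be a cutoff on the unit square with $|\nabla\psi|\le C\beta^{1/2}$, vanishing within distance $\beta^{-1/2}$ of the boundary and equal to $1$ beyond distance $2\beta^{-1/2}$. Take the lattice gradient of $x\mapsto L(\psi f)(x/L)$, with the origin at the corner of $B$. On $B_i$ it differs from $\nabla f(z_i)$ by at most
\[
\osc\nabla f+C\beta^{1/2}\sup|f|+1_{\{i\text{ is in the boundary layer}\}}\sup|\nabla f|,
\]
where $\osc$ and $\sup$ are over the ball of radius $2/N$ about $z_i$. By Morrey's inequality on these balls and H\"older's inequality, the three terms have norms at most $C\|\nabla f\|_{L^8}$ times $\beta^{-1}$, $\beta^{-1/2}$ and $\beta^{-1/16}$, respectively. For flows, evaluate the same function on faces.
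\end{proof}

We use the lemma as follows. Given a step field, add in each $B_i$ the minimiser defining $r_i$. The result has normalised energy $\avg_ir_i(j(z_i))$. An additional error of size $\kappa$ in $\ell^4$ changes the square root of this energy by at most $C\kappa(\Phi^{(2)}_{3B})^{1/4}$, and $\Phi^{(2)}_{3B}/X^2$ has bounded moments. The same applies to $a_i$, with $\Phi^{(-2)}_{3B}$.

\begin{lemma}\label{lem:wave}
For all $k\ne0$, $\sigma_k\le C/(\beta|k|^2)$. If $|k_1|,|k_2|\ge\beta$ and $|k|\le N/\beta$, then, uniformly in $k$,
\[
\sigma_k=\frac{1+O(\eta)+o(1)}{4\pi^2\beta K|k|^2}.
\]
\end{lemma}

\begin{proof}
Assume $|k_1|\ge|k_2|$. The function $\hat u_k$ equals $f_k(z_i)/L^2$ on $B_i$, and sums to zero along each row. It is therefore the divergence of a flow $\Theta_0/L$ along the rows of $B$. Summing a geometric series shows that $\Theta_0$ is within $C/N$ of the step field of
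\[
j_0(z)=\Big(\frac{f_k(0,z_2)-f_k(z)}{2\pi\mathrm ik_1},\,0\Big).
\]
Thus $|\Theta_0|\le C/|k|$, and Thomson's principle gives the first claim.

For the second claim, let $j=-kf_k/(2\pi\mathrm i|k|^2)$. This is the gradient of a banded function. Also $j-j_0=\nabla^\perp f$, where $f$ is banded and $|\nabla f|\le C/|k|$. By Lemma~\ref{lem:glue}, there are $\Theta\in\Theta_0+\cC_B$ and $\Theta'\in\cG_B$ which, up to errors $o(1/|k|)$ in $\ell^4$, equal the step field of $j$ plus the minimisers for the $r_i$ and the $a_i$, respectively.

Thomson's principle applied to $\Theta/L$ gives
\[
4\pi^2|k|^2\beta K\sigma_k\le E_W\avg_i\br_i(k/|k|)+o(1)=1+O(\eta)+o(1).
\]
For the lower bound, $\Theta'$ is a gradient and $\Theta/L$ has divergence $\hat u_k$. Summation by parts and Cauchy--Schwarz give
\[
\big|\avg_B\Theta\cdot\overline{\Theta'}\big|^2\le\beta\,\cR(\hat u_k)\,\frac1{|B|}\sum_{xy\in E(B)}e^{t_x+t_y}|\Theta'_{xy}|^2 .
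\]
The expectation of $X$ times the last normalised sum is $K(1+O(\eta)+o(1))/(4\pi^2|k|^2)$. By orthogonality in each $B_i$, the average on the left equals $(1+o(1))/(4\pi^2|k|^2)$, with the error small in $L^1(P_W)$. Here the $\ell^4$ errors are paired with fields whose $\ell^{4/3}$ norms are controlled by their energies and by $\Phi_{3B}^{(\pm2)}$, through H\"older's inequality. Take square roots and expectations, and apply Cauchy--Schwarz once more.
\end{proof}

The frequencies excluded in the second claim contribute $O(\beta^{-1}\log\beta)$ to $\sum_k\sigma_k$. Hence
\begin{equation}\label{eq:trace}
\sum_k\sigma_k=\delta/K+O(\eta\delta)+o(1).
\end{equation}

\begin{proposition}\label{prop:step}
For unit vectors $\omega$,
\[
E_W\br_B(\omega)\le\big(1-2\delta/K+O(\eta\delta)+o(1)\big)\,E_W\avg_i\br_i(\omega).
\]
The same inequality holds for $\ba$.
\end{proposition}

\begin{proof}
Let $0\le m_0\le1$ be a radial cutoff supported in $\beta\le|k|\le N/\beta$. Choose it equal to $1$ on $2\beta\le|k|\le N/2\beta$, with $|\nabla^nm_0(k)|\le C_n|k|^{-n}$. With $\hat h_k=\avg_ih_if_k(z_i)$, put
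\[
j(z)=-\sum_km_0(k)\frac{(\omega\cdot k^\perp)k^\perp}{|k|^2}\hat h_k\overline{f_k(z)},\qquad j_i=j(z_i).
\]
Then $j=\nabla^\perp f$ for a real banded $f$. The Marcinkiewicz multiplier theorem and the Marcinkiewicz--Zygmund sampling inequalities \cite{Zy} bound both $\|j\|_{L^8}^8$ and $\avg_i|j_i|^8$ by $C\avg_ih_i^8$. By Lemma~\ref{lem:glue},
\[
E_W\br_B(\omega)\le E_W\avg_i\big(\br_i(\omega)+2\br_i(\omega,j_i)+\br_i(j_i)\big)+o(1).
\]
Lemma~\ref{lem:wave} and the symmetry $k\mapsto k^\perp$ show that, for $n=1,2$,
\[
\sum_km_0(k)^n\frac{(\omega\cdot k^\perp)^2}{|k|^2}\sigma_k=\frac\delta{2K}+O(\eta\delta)+o(1).
\]
Apply Lemma~\ref{lem:cov} with $p=1$, $Y_i=Kr_i(\omega,\mathbf e_d)$ and $\alpha=\omega_d$, for each coordinate vector $\mathbf e_d$. This gives
\[
E_W\avg_i\br_i(\omega,j_i)=-2\delta/K+O(\eta\delta)+o(1).
\]
By \eqref{eq:sandwich}, \eqref{eq:small} and \eqref{eq:var},
\[
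E_W\avg_i\br_i(j_i)\le e^\eps E_W\avg_i|j_i|^2+O_Q(\delta^{3/2})+o(1)=2\delta/K+O(\eta\delta)+o(1).
\]
The claim follows, since $E_W\avg_i\br_i(\omega)$ is $1+O(\eta)+o(1)$ and is bounded away from $0$ by \eqref{eq:sandwich}. For $\ba$, replace $k^\perp$ by $k$, reverse the sign of $j$, and use Lemma~\ref{lem:cov} with $p=-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
Let $B$ have scale $0<s\le s_1$, and put $I(s)=\int_0^s\sup_{u'\le u}\eps(u')\,du$. Iterate \eqref{eq:ito} and \eqref{eq:trace} as described above. Recall that $O(\eta\delta)=O(\eps\delta)+O_Q(\delta^{3/2})$, and note that $\int_0^sdu/K(u)=-\frac13\log K(s)$. We find
\[
e^{-CI(s)}X_B^p\preceq K(s)^{p(2p+3)/3}\Phi_B^{(p)}\preceq e^{CI(s)}X_B^p .
\]
Iterate Proposition~\ref{prop:step} in the same way, with $W=W'X_A^{\pm1}$. For single vertices $r_{\{x\}}(\omega)\approx\phi_x$ and $a_{\{x\}}(\omega)\approx1/\phi_x$. Therefore
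\begin{align*}
r_B(\omega)&\preceq e^{CI(s)}K(s)^{2/3}\Phi_B\preceq e^{C'I(s)}X_B/K(s),\\
a_B(\omega)&\preceq e^{CI(s)}K(s)^{2/3}\Phi_B^{(-1)}\preceq e^{C'I(s)}K(s)/X_B .
\end{align*}
The constant $C'$ does not depend on $W'$, so $\eps(s)\le C'I(s)$. As $\eps$ is bounded, Gr\"onwall's lemma gives $\eps=0$ on $[0,s_1]$. This proves \eqref{eq:flow} for $0<s\le s_1$. The case $s=0$ and the moment bound follow from Lemma~\ref{lem:apriori}.

It remains to advance the induction. By \eqref{eq:drift}, $\mathsf H(0)$ holds. Assume $\mathsf H(s_1)$, and partition a box $B$ of scale $s_1+\delta\le s_*$ into boxes $B_i$ of scale $s_1$. By \eqref{eq:flow},
\[
\avg_iX_i\approx K(s_1)^{5/3}\Phi_B\ge2\gamma\Phi_B .
\]
By \eqref{eq:chibd} and $\mathsf H(s_1)$ for the tame functions $W\Phi_i/\Phi_B$, we have $E_W\avg_i|X_i-\chi_i|/\Phi_B\to0$. So \eqref{eq:drift} gives $\chi_B\ge(\frac32\gamma-C\delta)\Phi_B$ with probability tending to $1$. Hence $\mathsf H(s_1+\delta)$ holds for $\delta\le\gamma/2C$, and finitely many steps reach $s_*$.
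\end{proof}

\section{Asymptotics of the correlation length}\label{sec:sharp}

\subsection{The two-point function and the upper bound}

Let $B$ have scale $s<1/3$. By \eqref{eq:flow} with $p=-1,-\frac12,-\frac32$, we have $\Phi_B^{(-1)}\Phi_B^{(-1/2)}\approx K(s)^{2/3}\Phi_B^{(-3/2)}$. Thus \eqref{eq:magic} gives
\begin{equation}\label{eq:profile}
\E\sum_T\frac{|T\cap B|^2}{|B|^2}=\avg_{x,y\in B}\P[x\lr y]=\big[\Phi_B^{(-1)}\Phi_B^{(-1/2)}\big]\longrightarrow(1-3s)^{2/3}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
For $s<1/3$, apply \eqref{eq:profile} to finite-volume approximations of $\P_\beta$ (see Appendix~\ref{app}). Connection probabilities converge because of \eqref{eq:gap}. For $s\ge1/3$, the left-hand side of \eqref{eq:profile} is, by convexity, at most its average over sub-boxes of any scale $s'<1/3$. Let $s'\uparrow1/3$.
\end{proof}

\begin{proof}[Proof of the second assertion of Theorem~\ref{thm:gap}]
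Use Section~\ref{sec:gap} with regular meaning equal to $\beta$. Let $\ell$ be a power of $2$ within a factor $2$ of $e^{2\pi\beta/3}$. Cover $\Lambda_\ell$ by boxes of scale $s<1/3$, and apply \eqref{eq:profile} and Minkowski's inequality. Since $s$ is arbitrary, $\mathsf P_2(\ell,\sigma)$ holds for some $\sigma=\sigma(\beta)\to0$.

Apply Lemma~\ref{lem:thin} with $\theta=9$, $J=\lceil\sigma\beta\rceil$, and $A$ of order $\beta$. This gives $\mathsf P_1(\ell_0,\theta_0)$ with $\theta_0\le C\sqrt\sigma+C/\beta\to0$ and $\log\ell_0=2\pi\beta/3+o(\beta)$. Proposition~\ref{prop:gap} completes the proof.
\end{proof}

\subsection{The lower bound}

The following triangle inequality takes the place of positive association.

\begin{lemma}\label{lem:metric}
Let $d(x,y)=[e^{3t_x}(t_x-t_y)]$. Then $\P[x\lr y]\ge e^{-d(x,y)}$ and $d(x,z)\le d(x,y)+d(y,z)$.
\end{lemma}

\begin{proof}
The first claim is \eqref{eq:magic} and Jensen's inequality.

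For the second, let $H=\operatorname{diag}(\lambda)-(\beta_{xy})$, where $\lambda\in\R^V$ has density proportional to $1_{H>0}\,e^{-\sum\lambda_x/2}(\det H)^{-1/2}$. We use a result of Sabot, Tarr\`es and Zeng \cite[Theorem~3 and its proof]{STZ}. For each $x$, the field defined by $e^{t_y}=H^{-1}_{xy}/H^{-1}_{xx}$ has density proportional to $e^{-\sum\beta_{yz}\cosh(t_y-t_z)}D(t)^{1/2}$ on $\{t_x=0\}$. It is independent of the gamma variable $1/H^{-1}_{xx}$, and $\det H=D(t)/H^{-1}_{xx}$.

Reweighting by $\det H$ changes the exponent $1/2$ to $3/2$, for all $x$ at once. Under the reweighted law, $d(x,y)$ is therefore the mean of $-\log(H^{-1}_{xy}/H^{-1}_{xx})$. The expansion of $H^{-1}$ over walks gives $H^{-1}_{xz}\ge H^{-1}_{xy}H^{-1}_{yz}/H^{-1}_{yy}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:xi}]
The existence statements are proved in Appendix~\ref{app}. The upper bound in \eqref{eq:twosided} follows from Theorem~\ref{thm:gap}.

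Fix $s<1/3$. Apply Proposition~\ref{prop:flow} with $W=e^{3t_x}$. For large $\beta$, in all sufficiently large volumes,
\[
d(x,y)\le\tfrac12\log E_W(\phi_y/\phi_x)\le C_s\qquad\text{whenever }|x-y|\le e^{2\pi\beta s}.
\]
By Lemma~\ref{lem:metric}, $\P_\beta[0\lr x]\ge\exp(-2C_s(1+|x|e^{-2\pi\beta s}))$ for all $x$. Taking $s$ close to $1/3$ proves the lower bound. The asymptotics of $\xi(\beta)$ and of $\E_\beta|T_0|=\sum_x\P_\beta[0\lr x]$ follow from \eqref{eq:twosided}.
\end{proof}

\appendix
\section{The infinite-volume limit}\label{app}

Here $\beta$ is fixed and constants may depend on it. The only input is the first assertion of Theorem~\ref{thm:gap}. We follow the classical route from a spectral gap to spatial mixing \cite{Ma} and then to ratio mixing \cite{Al}.

Consider the following reversible dynamics. Each edge $e$ has a Poisson clock of rate $1+\beta_e$. When it rings, $e$ is removed. It is then inserted with probability $\beta_e/(1+\beta_e)$, unless its endpoints are connected. The next lemma is not new (see \cite{CCCYZ,LL}); we include a proof by the Bochner method of \cite{BCDP}.

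\begin{lemma}\label{lem:spec}
The dynamics has spectral gap at least $1$.
\end{lemma}

\begin{proof}
Let $b_e(F)$ be the rate at which $e$ is added to $F$. Put $b_{ee'}(F)=b_e(F)b_{e'}(F\cup e)$, taken to be zero if $b_e(F)=0$, and $D_ef(F)=f(F\cup e)-f(F)$. Edges are removed at rate $1$. Expanding the square and using reversibility, the generator $\mathcal L$ satisfies
\[
\E(\mathcal Lf)^2=-\E f\mathcal Lf+\E\sum_{e,e'}b_{ee'}(D_eD_{e'}f)^2+\E\sum_{e,e'}(b_eb_{e'}-b_{ee'})D_ef\,D_{e'}f .
\]
Now $b_eb_{e'}-b_{ee'}$ equals $b_eb_{e'}$ if $e$ and $e'$ join the same two trees, and is $0$ otherwise. So the last sum is a sum of squares, and $\E(\mathcal Lf)^2\ge-\E f\mathcal Lf$.
\end{proof}

\begin{lemma}\label{lem:mix}
Let $|f|\le1$ depend only on the edges in $\Lambda_{n/8}$. If two systems of weights agree and are at most $\beta$ on $\Lambda_n$, then the corresponding expectations of $f$ differ by at most $Ce^{-cn^{1/5}}$.
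\end{lemma}

\begin{proof}
Let $g$ be the indicator of an edge leaving $\Lambda_{n/2}$. We first bound $\Cov(f,g)$. Run the stationary dynamics $(F_u)$ up to time $u=n^{1/5}$. By Lemma~\ref{lem:spec},
\[
|\Cov(f,g)|\le e^{-2u}+\big|\E\Cov(f(F_u),g(F_u)\mid F_0)\big| .
\]
Modify the dynamics so that edges in $\Lambda_{3n/4}$ test connectivity only within distance $r=n^{1/5}$. By stationarity and \eqref{eq:gap}, the two processes agree up to time $u$ except with probability $Cn^2ue^{-cr}$.

In the modified process, the values of $f$ and $g$ are determined by $F_0$ and the updates within distance $n/8$ of their supports, unless there is a time-ordered chain of $m=\lfloor cn/r\rfloor$ rings at successive distances at most $Cr$. This has probability at most $Cn^2(Cr^2u)^m/m!$. The two sets of updates are independent. Hence $|\Cov(f,g)|\le Ce^{-cn^{1/5}}$.

Now multiply the weights of all edges leaving $\Lambda_{n/2}$ by $w\in[0,1]$. Then $\partial_w\E f=w^{-1}\sum_g\Cov(f,g)$. Each covariance obeys the bound above, and is also at most $2w\beta$. Integrate over $w$. At $w=0$ the expectation depends only on the weights in $\Lambda_{n/2}$.
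\end{proof}

Lemma~\ref{lem:mix} shows that $\P_\beta$ exists and does not depend on the approximating sequence. It is therefore invariant under the symmetries of $\Z^2$.

Next let $r=\lceil\sqrt n\rceil$, and let $A$ be an event of positive probability depending on the edges in $\Lambda_n$. Perform the same interpolation on the edges $e$ leaving $\Lambda_{n+r/2}$. This gives $\partial_w\log\P[A]=w^{-1}\sum_e(\P[e\mid A]-\P[e])$. Each difference is at most $w\beta$ in absolute value. By Lemma~\ref{lem:mix} centred at $e$, it is also at most $Ce^{-cr^{1/5}}$. So changing the weights outside $\Lambda_{n+r}$ changes $\P[A]$ by a factor $1+o(1)$. For large $n$, and $A'$ depending on the edges outside $\Lambda_{n+r}$, it follows that
\begin{equation}\label{eq:ratio}
\tfrac12\P_\beta[A]\P_\beta[A']\le\P_\beta[A\cap A']\le2\P_\beta[A]\P_\beta[A'].
\end{equation}

\begin{proof}[Existence of $\xi(\beta)$]
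Let $\pi_n=\P_\beta[0\lr\partial\Lambda_n]$ and $n'=n+r+1$. Decompose a path at its last visit to $\partial\Lambda_{n'}$. By \eqref{eq:ratio}, $\pi_{n'+m}\le Cn\pi_n\pi_m$ for all $m$. Iterating gives $\limsup_kk^{-1}\log\pi_k\le\log(Cn\pi_n)/n'$ for all large $n$. Hence $\lim_nn^{-1}\log\pi_n$ exists, and it is negative by \eqref{eq:gap}.

The endpoints of a straight segment of length $m$ are connected with probability at least $c^m$, conditionally on all edges that do not touch its interior. Indeed, either they are already connected, or one may open the segment and close the other edges touching its interior. In particular the limit above is finite.

Given $k$, choose $n$ maximal with $2n+r<k$. By symmetry, there is $x$ with $x_1=n$ such that $0\lr x$ inside $\Lambda_n$ with probability at least $\pi_n/8n$. Intersect this event with its mirror image in $\Lambda_n((k,0))$, using \eqref{eq:ratio}. Then join $x$ to its mirror image along a segment. This gives
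\[
c^{\sqrt k}\pi_n^2/(Cn^2)\le\P_\beta[0\lr(k,0)]\le\pi_k .
\]
As $2n/k\to1$, the limit defining $\xi(\beta)$ exists and lies in $(0,\infty)$.
\end{proof}

\end{document}
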